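\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\title{Tame points and Euler characteristics over semitame fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We study when the defect of a semitame field can obstruct the existence of rational points. We show that over a henselian semitame field of rank one and residue characteristic $p$, a smooth proper variety has a point in a tame extension as soon as it carries a coherent sheaf whose Euler characteristic is prime to $p$. More generally, we bound the wild part of the index by Euler characteristics. It follows that the index of a smooth proper variety over the maximal abelian extension of $\Q_p$ divides the Euler characteristic of each of its coherent sheaves, for every $p$ and in every dimension. In particular, every rationally connected variety over this field has a zero-cycle of degree one.
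\end{abstract}
\maketitle

\section{Introduction}

Tame fields are the valued fields of positive residue characteristic over which rational points are best understood (cf.~\cite{K3}). They are also rare. Rzepka and Szewczyk \cite{RS} showed that a henselian field of rank one is tame only if no defect appears anywhere in its algebraic closure, and they compared tame fields with several wider classes. One of these is the class of semitame fields of \cite{KR}. It contains the maximal abelian extension $\Q_p^{ab}$ of $\Q_p$, the ramified $\Z_p$-extensions of $p$-adic fields, and the perfect hull of $\F_q((t))$. All of these fields have defect extensions. One would like to know which results about tame fields survive in the presence of this defect.

Over a tame field, every nonempty variety has a point in a tame extension. We prove that over a semitame field this remains true for a large class of varieties, which is described by a single numerical condition. Below, $K^r$ is the maximal tame extension of $K$, and $\chi(X,\cF)=\sum_i(-1)^i\dim_K H^i(X,\cF)$.

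\begin{theorem}\label{main}
Let $(K,v)$ be a henselian semitame field of rank one and residue characteristic $p>0$. Let $X$ be a nonempty proper $K$-scheme, assumed smooth if $K$ is imperfect, and let $\cF$ be a coherent sheaf on $X$. Then $X$ has a point in a finite extension of $K^r$ whose degree divides $\chi(X,\cF)$.

In particular, if $\chi(X,\cF)$ is prime to $p$, then $X$ has a point in a finite tame extension of $K$.
\end{theorem}

The conclusion fails if ``semitame'' is replaced by ``defectless'' (Example~\ref{ex}).

The {\bf index} of $X$ is the greatest common divisor of the degrees of its closed points. Esnault, Levine and Wittenberg \cite{ELW} studied it over henselian discretely valued fields with algebraically closed residue field. They proved that it divides $\chi(X,\cF)$ up to a power of $p$, and that it divides $\chi(X,\cF)$ if $p>\dim X+1$. Their method uses prime-to-$p$ alterations, which give no information at $p$. Over semitame fields, Theorem~\ref{main} supplies the missing prime.

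\begin{theorem}\label{index}
Let $K$ be a semitame algebraic extension of $\Q_p^{ur}$, or of $k((t))$ with $k$ algebraically closed of characteristic $p$. Then the index of every smooth proper $K$-variety $X$ divides $\chi(X,\cF)$ for every coherent sheaf $\cF$ on $X$.

In particular, every smooth projective rationally connected variety over $\Q_p^{ab}$ has a zero-cycle of degree one.
\end{theorem}

The last assertion is the zero-cycle form, for the $C_1$ field $\Q_p^{ab}$, of the conjecture of Lang, Manin and Koll\'ar that rationally connected varieties over $C_1$ fields have rational points. Over the maximal tame extension of $\Q_p^{ab}$ we obtain the conjecture itself (Corollary~\ref{padic}). The closest earlier result over such fields that we know is due to Kartas \cite{Ka}. He finds points on rationally connected varieties over perfectoid fields, provided that the field contains a finite extension of $\Q_p^{ur}$ depending on the complexity of the variety. No condition of this kind occurs here.

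The proof has two parts. In Section~\ref{sec_inv} we use the Euler characteristic to find a valuation on a function field which is fixed by the wild inertia group. This rests on a fixed point theorem of Haution \cite{H} and on the d\'evissage of \cite{ELW,W}. In Section~\ref{sec_points} we turn this valuation into a rational point, without any resolution of singularities. We go up a tower of curves, as Kuhlmann does for tame fields \cite{K3}, and keep track of the Galois action, as Jarden and Kiehne do for PAC fields \cite{JKi}. At each step we average a local coordinate against an element of trace one and very small negative value. Related descent results for discs are due to Temkin \cite{T} over deeply ramified fields, and to Ducros and Loeser \cite{DL} for tame extensions. For a different way of transferring results from tame to perfectoid fields, see \cite{JK}. Section~\ref{sec_proofs} contains the proofs of the two theorems and some consequences.

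We do not settle the two problems which motivate \cite{RS}, local uniformization and the decidability of $\F_q((t))$. Nor do we obtain Theorem~\ref{index} for $\Q_p^{ur}$ itself. For recent work on the corresponding difficulty over imperfect fields, see \cite{KK}.

\section{Preliminaries}

We write $vK$, $Kv$, $\cO_K$ and $\cM_K$ for the value group, residue field, valuation ring and maximal ideal of a valued field $(K,v)$. Its henselization is $K^h$, its completion is $\hat K$, and its algebraic closure is $\tilde K$. The compositum of two fields is denoted by $K.L$. Throughout, $p>0$ is the residue characteristic. General facts on valuations can be found in \cite{EP}.

We often use the universal property of the henselization: an embedding of $(K,v)$ in a henselian field has exactly one extension to an embedding of the valued field $K^h$.

\subsection{Semitame fields}

Let $(K,v)$ be henselian. The value group of $K^r$ is the $p'$-divisible hull of $vK$, its residue field is the separable closure of $Kv$, and its absolute Galois group is a pro-$p$ group. If $L|K$ is algebraic, then $L^r=L.K^r$ (cf.~\cite[Section 2.2]{RS}).

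A nontrivially valued field $(K,v)$ is called {\bf semitame} if $vK$ is $p$-divisible and the Frobenius map is surjective on $\cO_{\hat K}/p\cO_{\hat K}$. Its residue field is then perfect. In characteristic $p$, a semitame field is dense in its perfect hull, and every perfect nontrivially valued field is semitame. Algebraic extensions of semitame fields are semitame \cite[Theorem 1.5]{KR}. If $K$ is semitame of rank one, then $\hat K$ is a perfectoid field.

\begin{lemma}\label{perfectoid}
Let $(K,v)$ be a perfect henselian semitame field of rank one.
\begin{enumerate}
\item The group $\Gal(\tilde K|K)$ has $p$-cohomological dimension at most $1$.
\item The following holds in $(K,v)$ and in all of its elementary extensions.

\smallskip\noindent
{\bf (TR)} If $L_0|K$ is finite, $L|L_0$ is finite Galois and $0<\varepsilon\in vK$, then there is $c\in L$ with $\Tr_{L|L_0}c=1$ and $vc>-\varepsilon$.
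\end{enumerate}
\end{lemma}

\begin{proof}
The fields $K$ and $\hat K$ have the same absolute Galois group. By \cite[Theorem 3.7]{Sch} it is the absolute Galois group of a field of characteristic $p$. This gives (1), by \cite[II.2.2]{Se}.

By the almost purity theorem for perfectoid fields (\cite[Section 6.6]{GR}, \cite{Sch}), the trace maps $\cM_{\hat L}$ onto $\cM_{\hat L_0}$. Write an element $b\in K$ with $0<vb<\varepsilon$ as the trace of an element of $\cM_{\hat L}$ and divide by $b$. We obtain an element of $\hat L$ of trace $1$ and value $>-\varepsilon$. Approximating it by an element of $L$ and dividing by the trace of the latter, we obtain $c$.

The valuation of a finite extension of a henselian field is computed by the norm. Hence for each degree $[L:K]$, assertion (TR) is a first-order sentence.
\end{proof}

\subsection{Function fields of transcendence degree one}

We need two theorems of Kuhlmann, in the case of an algebraically closed ground field.

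\begin{theorem}\label{rational}
Let $E$ be an algebraically closed nontrivially valued field. Let $(F|E,v)$ be a function field of transcendence degree $1$ with $Fv=Ev$.
\begin{enumerate}
\item If $vF=vE$, then $F\subseteq E(y)^h$ for some $y\in F$.
\item If $vF\neq vE$, then $vF=vE\oplus\Z vy$ for some $y\in F$, and $F\subseteq E(y)^h$ for every such $y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is the henselian rationality theorem of \cite{K2}; see also \cite{DL}. In case (2), the group $vF/vE$ is torsion free and finitely generated of rank $1$, so $y$ exists. The extension $F^h|E(y)^h$ is finite and immediate. By the Generalized Stability Theorem \cite{K1}, the field $E(y)^h$ is defectless. Hence the extension is trivial.
\end{proof}

\subsection{Euler characteristics}

\begin{lemma}\label{devissage}
Let $X$ be a proper scheme over a field and $\cF$ a coherent sheaf on $X$. Then $\chi(X,\cF)$ is a $\Z$-linear combination of numbers $\chi(Z,\cO_Z)$, where each $Z$ is integral and projective, admits a morphism to $X$, and satisfies $\dim Z\leq\dim\operatorname{supp}\cF$.

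If $g\colon X'\to X$ is a birational morphism of integral proper schemes, then $\chi(X',\cO_{X'})-\chi(X,\cO_X)$ is such a combination with $\dim Z<\dim X$.
\end{lemma}

\begin{proof}
The sheaves $g_*\cO_{X'}/\cO_X$ and $R^ig_*\cO_{X'}$ for $i>0$ are supported in dimension $<\dim X$. By the Leray spectral sequence, the second assertion therefore follows from the first one in smaller dimension.

In the Grothendieck group, $\cF$ is a combination of structure sheaves of integral closed subschemes of its support. By Chow's Lemma each of these subschemes has a projective birational modification. So the first assertion follows from the second, and we conclude by induction on the dimension.
\end{proof}

The next fact is due to Haution \cite{H}. We include a short proof.

\begin{lemma}\label{fixed}
Let $k$ be algebraically closed of characteristic $p$. Let a finite $p$-group $P$ act on a projective $k$-scheme $Y$, and let $\mathcal G$ be a $P$-equivariant coherent sheaf with $\chi(Y,\mathcal G)$ prime to $p$. Then the support of $\mathcal G$ contains a $k$-point fixed by $P$.
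\end{lemma}

\begin{proof}
We use induction on $|P|$, the case $P=1$ being clear. Take a central subgroup $C=\langle\sigma\rangle$ of order $p$, and let $q\colon Y\to Y/C$ be the quotient map. The sheaf $W=q_*\mathcal G$ has the endomorphism $N=\sigma-1$, and $N^p=0$. For $0\leq j<p$ let $W_j$ be the kernel of the surjection
\[
N^{p-1-j}\colon\; N^jW/N^{j+1}W\longrightarrow N^{p-1}W .
\]
The sheaves $W_j$ are $P/C$-equivariant, and
\[
\chi(Y,\mathcal G)=p\,\chi(Y/C,N^{p-1}W)+\sum_j\chi(Y/C,W_j).
\]
So some $W_j$ has Euler characteristic prime to $p$. By induction its support contains a point $z$ fixed by $P/C$.

Outside the image of the fixed locus of $C$, the map $q$ is a $C$-torsor. There $W$ is \'etale locally of the form $W'\otimes_k k[C]$, so that $W_j=0$. Hence $z$ has a single preimage in $Y(k)$. This point is fixed by $P$ and lies in the support of $\mathcal G$.
\end{proof}

\section{Valuations fixed by wild inertia}\label{sec_inv}

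{\bf In this section and the next, $(K,v)$ is a perfect henselian field with divisible value group and algebraically closed residue field $k$ of characteristic $p$.} Then $K=K^r$, so $G:=\Gal(\tilde K|K)$ is a pro-$p$ group. If $F|K$ is a regular extension, we let $G$ act on $F.\tilde K=F\otimes_K\tilde K$ through the second factor.

\begin{lemma}\label{minimal}
Let $X$ be a proper $K$-scheme with a coherent sheaf whose Euler characteristic is prime to $p$. Then there is a geometrically integral projective $K$-scheme $Z$, admitting a morphism to $X$, with the following property:

\smallskip\noindent
$(*)$ if $Z'\to Z$ is a birational morphism with $Z'$ integral and projective, then $\chi(Z',\cO_{Z'})$ is prime to $p$.
\end{lemma}

\begin{proof}
By Lemma~\ref{devissage} there is an integral projective $Z$ mapping to $X$ with $\chi(Z,\cO_Z)$ prime to $p$. Choose one of minimal dimension. The second part of Lemma~\ref{devissage} then yields $(*)$.

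Let $K_1$ be the algebraic closure of $K$ in the function field of $Z$. The normalization of $Z$ is a $K_1$-scheme, so its Euler characteristic over $K$ is divisible by $[K_1:K]$. This degree is a power of $p$, so $K_1=K$ by $(*)$. As $K$ is perfect, $Z$ is geometrically integral.
\end{proof}

\begin{proposition}\label{invariant}
Let $Z$ be a geometrically integral projective $K$-scheme which satisfies $(*)$, and let $F$ be its function field. Then the valuation of $\tilde K$ has a $G$-invariant extension to $F.\tilde K$ with residue field $k$.
\end{proposition}

\begin{proof}
For $\sigma\in G$ and $0\ne f\in F.\tilde K$, consider the following condition on an extension $w$ of $v$ from $\tilde K$ to $F.\tilde K$:
\begin{equation}\label{cond}
wf\geq 0\;\Longrightarrow\; w(\sigma f-f)>0 .
\end{equation}
We first show that any finitely many of these conditions can be satisfied.

Take a finite Galois extension $K'|K$, with group $P$ and valuation ring $\cO'$, and a finite $P$-stable set $S\subset (F.K')^\times$ which contains the elements $f$ in question. Embed $Z$ in a projective space. We may assume that the embedding is given by $a_0=1,a_1,\dots,a_n\in F$. Form the product of $\cO'$-submodules of $F.K'$
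\[
M:=\Big(\sum_i\cO'a_i\Big)\prod_{f\in S}(\cO'+\cO'f),
\]
and set $R:=\bigoplus_{m\geq0}M^m$. The module $M$ is finitely generated and $P$-stable.

Let $A\subset F.K'$ be any local ring of $\Proj R$. Then $MA$ is principal, so each of the factors of $M$ generates an invertible fractional ideal of $A$. It follows that $\sum_i Aa_i$ is principal, and that
\begin{equation}\label{either}
f\in A\quad\text{or}\quad f^{-1}\in A\qquad\text{for all } f\in S .
\end{equation}

By Galois descent, $K'M=V\otimes_KK'$ for a finite-dimensional subspace $V$ of $F$, which contains all $a_i$. The integral projective scheme $Z':=\Proj\bigoplus_m V^m$ has function field $F$, and $Z'\times_KK'$ is the generic fibre of $\Proj R$. The $a_i$ generate an invertible sheaf on this fibre, hence also on $Z'$. So they define a birational morphism $Z'\to Z$. By $(*)$, the number $\chi(Z',\cO_{Z'})$ is prime to $p$.

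Each $M^m$ is a finitely generated torsion free module over a valuation ring. So it is free, of rank $\dim_KV^m$. Hence the special fibre $Y:=\Proj(R\otimes_{\cO'}k)$ has the same Hilbert polynomial as $Z'$, and $\chi(Y,\cO_Y)$ is prime to $p$. Since $K'v=k$, the action of $P$ on $Y$ is $k$-linear. By Lemma~\ref{fixed} it has a fixed $k$-point.

Let $A$ be the local ring of $\Proj R$ at this point. It is $P$-stable, it dominates $\cO'$, and $P$ acts trivially on its residue field $k$. Choose a valuation $w$ of $F.\tilde K$ which dominates $A$. It extends $v$, because $K'$ is henselian. If $f\in S$ and $wf\geq0$, then $f\in A$ by (\ref{either}). Thus $\sigma f-f$ lies in the maximal ideal of $A$ for all $\sigma$, and (\ref{cond}) holds.

The space of all extensions of $v$ to $F.\tilde K$ is compact in the patch topology, and each condition (\ref{cond}) defines a closed subset. So some extension $w$ satisfies all of them. Its valuation ring is then $G$-stable, and $G$ acts trivially on its residue field.

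Finally, compose $w$ with a valuation of its residue field which is trivial on $k$ and has residue field $k$. Such a valuation exists because $k$ is algebraically closed. The composition is again $G$-invariant.
\end{proof}

\section{From invariant valuations to rational points}\label{sec_points}

{\bf In this section we assume in addition that $(K,v)$ is semitame of rank one.}

\begin{theorem}\label{embedding}
Let $F|K$ be a regular function field. Assume that the valuation of $\tilde K$ has a $G$-invariant extension $v$ to $F.\tilde K$ with residue field $k$. Then $(F,v)$ embeds over $K$ in an elementary extension of $(K,v)$. In particular, every $K$-variety with function field $F$ has a $K$-rational point.
\end{theorem}

The proof occupies the rest of the section. Fix a $|K|^+$-saturated elementary extension $(K^*,v)$ of $(K,v)$. Let $\Omega\supseteq\tilde K$ be its algebraic closure, and set $G^*:=\Gal(\Omega|K^*)$. The field $K^*$ is perfect and henselian, it satisfies (TR), and we have $v\Omega=vK^*$ and $\Omega v=K^*v$. The extension $K^*|K$ is regular, so the restriction $G^*\to G$ is onto.

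Extend $v$ to $\tilde F$. Its residue field remains $k$.

\begin{lemma}\label{section}
The action of $G$ on $\tilde K$ extends to a continuous action on $\tilde F$ which fixes $F$ and preserves $v$.
\end{lemma}

\begin{proof}
Let $D\subseteq\operatorname{Aut}(\tilde F|F)$ be the decomposition group of $v$. Each $\sigma\in G$ preserves $v$ on $F.\tilde K$, and any two extensions of $v$ from $F.\tilde K$ to $\tilde F$ are conjugate. Hence the restriction $D\to G$ is onto. By Lemma~\ref{perfectoid}, $G$ is a pro-$p$ group of cohomological dimension at most $1$. So it is projective, and $D\to G$ has a continuous homomorphic section.
\end{proof}

Take a transcendence basis $x_1,\dots,x_n$ of $F|K$. Let $E_j\subseteq\tilde F$ be the algebraic closure of $K(x_1,\dots,x_j)$, and let $L_j$ be the fixed field of $G$ in $E_j$. Since $G$ acts faithfully on $\tilde K$ and preserves $v$, the field $L_j$ is henselian and $E_j=L_j\otimes_K\tilde K$. We have $L_0=K$ and $F\subseteq L_n$. We shall embed the valued fields $L_j$ in $K^*$ by induction on $j$.

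Assume that $B:=L_{j-1}$ has been embedded over $K$, and identify it with its image. The embedding extends to $E:=E_{j-1}=B\otimes_K\tilde K\to\Omega$. This extension preserves the valuation because $B$ is henselian. We let $G^*$ act on $\tilde F$ through $G$. Then its actions on $\tilde F$ and on $\Omega$ agree on $E$.

Take a finitely generated subextension $F_0|B$ of $L_j|B$ with $x_j\in F_0$. By saturation it suffices to embed every such $F_0$, over $B$, in an elementary extension of $K^*$.

The field $F_1:=F_0.\tilde K$ is a $G^*$-stable function field of transcendence degree $1$ over $E$. Choose $y\in F_1$ as in Theorem~\ref{rational}, so that $F_1^h=E(y)^h$. Choose a finite Galois extension $K'|K$ with $y\in F_0.K'$. Set $K'':=K'.K^*$ and $P:=\Gal(K''|K^*)$. The group $P\cong\Gal(K'|K)$ is a $p$-group.

\begin{lemma}\label{center}
After replacing $y$ by $y^{-1}$ if necessary, there are $d\in K''$ and a nonempty set $\Lambda\subseteq vE$ without maximum such that one of the following holds.
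\begin{itemize}
\item[(I)] $\Lambda=\{v(y-a)\mid a\in E\}$, and $v(d-a)=v(y-a)$ for all $a\in E$.
\item[(II)] $vy\notin vE$, $\Lambda=\{\alpha\in vE\mid\alpha<vy\}$, and $d=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $vF_1\ne vE$, so that $vy\notin vE$. The group $vE$ is divisible and nontrivial. So if the set $\Lambda$ in (II) is empty or has a maximum, then its complement is nonempty and has no minimum. In that case we pass to $y^{-1}$.

Suppose now that $F_1|E$ is immediate. Then the set $\Lambda$ in (I) has no maximum. For $\lambda\in\Lambda$ choose $a_\lambda\in E$ with $\lambda':=v(y-a_\lambda)>\lambda$. The balls
\[
B_\lambda:=\{z\in\Omega\mid v(z-a_\lambda)>\lambda\}
\]
form a chain. We claim that each of them meets $K''$.

Every $\tau\in\Gal(\Omega|K'')$ fixes $y$. Hence $v(y-\tau a_\lambda)=\lambda'$, and therefore $v(\tau a_\lambda-a_\lambda)\geq\lambda'$. Take a finite Galois extension $L|K''$ containing $a_\lambda$. By (TR) there is $c\in L$ of trace $1$ with $vc>\lambda-\lambda'$. Then
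\[
\Tr_{L|K''}(ca_\lambda)-a_\lambda=\sum_{\tau\in\Gal(L|K'')}\tau(c)\,(\tau a_\lambda-a_\lambda)
\]
has value $>\lambda$. This proves the claim.

The valued field $K''$ is interpretable in $K^*$, so it is $|K|^+$-saturated. Hence some $d\in K''$ lies in all $B_\lambda$. Given $a\in E$, take $\lambda>v(y-a)$. Then $v(d-a)=v(a_\lambda-a)=v(y-a)$.
\end{proof}

Call an element of an ordered group containing $v\Omega$ {\bf adjacent} if it is larger than all elements of $\Lambda$ and smaller than every $\delta\in v\Omega$ with $\delta>\Lambda$. Adjacent elements do not lie in $v\Omega$, and all of them induce the same cut in $v\Omega$.

We now amalgamate $F_1$ and $\Omega$ over $E$. Let $\cU$ be an ultrafilter on $E$ which contains the nested nonempty sets
\[
\{a\in E\mid v(a-d)\in\Lambda,\ v(a-d)>\lambda\},\qquad\lambda\in\Lambda .
\]
Consider the ultrapowers $E^{\cU}\subseteq\Omega^{\cU}$, and let $y^*\in E^{\cU}$ be the class of the identity map of $E$. The value $\gamma:=v(y^*-d)$ is adjacent.

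In case (I) we have $v(y^*-a)=v(y-a)$ for all $a\in E$. In case (II), $vy^*$ and $vy$ induce the same cut in $vE$. So in both cases, $y\mapsto y^*$ is an embedding of the valued field $E(y)$ in $E^{\cU}$ over $E$. It extends to $E(y)^h=F_1^h$. From now on we identify $y$ with $y^*$ and regard $F_1$ as a subfield of $E^{\cU}$.

Since $\gamma\notin v\Omega$, the element $y$ is transcendental over $\Omega$, and
\begin{equation}\label{gauss}
v\Big(\sum_i c_i(y-d)^i\Big)=\min_i\,(vc_i+i\gamma)\qquad(c_i\in\Omega).
\end{equation}
The field $N:=\Omega(y)^h=(F_1.\Omega)^h$ thus has value group $v\Omega\oplus\Z\gamma$ and residue field $K^*v$. As $E$ is algebraically closed, $F_1$ and $\Omega$ are linearly disjoint over $E$. Hence the actions of $G^*$ on these two fields combine to an action on $F_1.\Omega$. This action fixes $F_0.K^*$.

\begin{lemma}\label{preserve}
The action of $G^*$ on $F_1.\Omega$ preserves the valuation.
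\end{lemma}

\begin{proof}
Take $\sigma\in G^*$. We first show that $v(\sigma y-\sigma d)$ is adjacent. In case (II) it is equal to $v(\sigma y)=vy$, because $\sigma$ preserves the valuation of $F_1$.

Consider case (I). For $\lambda\in\Lambda$ choose $a\in E$ with $v(y-a)=v(d-a)>\lambda$. Since $\sigma$ preserves the valuations of $F_1$ and of $\Omega$, both $v(\sigma y-\sigma a)$ and $v(\sigma d-\sigma a)$ are larger than $\lambda$. Hence so is $v(\sigma y-\sigma d)$.

Suppose that $v(\sigma y-\sigma d)\geq\delta>\Lambda$ for some $\delta\in v\Omega$. As $\sigma y\in F_1\subseteq E^{\cU}$, \L o\'s's Theorem gives $a\in E$ with $v(a-\sigma d)\geq\delta$. Then $v(\sigma^{-1}a-d)\geq\delta$ with $\sigma^{-1}a\in E$, which contradicts (I). So the value is adjacent in this case too.

By (\ref{gauss}) and its analogue for $\sigma y-\sigma d$, the map $\sigma\colon\Omega(y)\to\Omega(\sigma y)$ is an isomorphism of valued fields. It extends to an embedding $\sigma'$ of the valued field $N$ in $\Omega^{\cU}$. The restriction of $\sigma$ to $F_1$ extends to an automorphism of the valued field $F_1^h=E(y)^h$. This automorphism agrees with $\sigma'$ on $E(y)$, hence on $E(y)^h$. So $\sigma=\sigma'$ on $F_1$ and on $\Omega$, and therefore on $F_1.\Omega$.

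Thus $\sigma$ preserves the valuation ring. It induces the identity on the value group, since it acts there in an order preserving way with finite orbits.
\end{proof}

The action of $G^*$ therefore extends to $N$. The following lemma contains the averaging argument.

\begin{lemma}\label{average}
There is an element $T\in N$ with $vT=\gamma$ such that $F_0\subseteq K^*(T)^h$.
\end{lemma}

\begin{proof}
We first check that every positive $\eta\in vN$ is larger than some positive element of $vK^*$. This is clear if $\eta\in v\Omega$. Otherwise $\eta=m(\gamma-\beta)$ with $0\neq m\in\Z$ and $\beta\in v\Omega$.
\begin{itemize}
\item If $m>0$, then $\beta<\gamma$. So there are $\lambda<\lambda'$ in $\Lambda$ with $\beta\leq\lambda$, and $\eta>\lambda'-\lambda$.
\item If $m<0$, then $\beta>\Lambda$. As $\Lambda$ has no maximum, saturation yields $\beta'\in vK^*$ with $\Lambda<\beta'<\beta$. Then $\gamma<\beta'$, and $\eta>\beta-\beta'$.
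\end{itemize}

Set $z:=y-d$. The group $G^*$ acts on $z$ through $P$, and it acts trivially on the residue field $K^*v$ of $N$. By Lemma~\ref{preserve} the elements $\sigma z/z$ are units. Their residues define a homomorphism $P\to(K^*v)^\times$, which is trivial because $P$ is a $p$-group. Hence $v(\sigma z-z)>\gamma$ for all $\sigma\in P$. By the first paragraph there is a positive $\varepsilon\in vK^*$ such that
\[
v(\sigma z-z)>\gamma+\varepsilon\qquad\text{for all }\sigma\in P .
\]
By (TR), choose $c\in K''$ with $\Tr_{K''|K^*}c=1$ and $vc>-\varepsilon$. Set
\[
T:=\sum_{\sigma\in P}\sigma(cz)=z+\sum_{\sigma\in P}\sigma(c)\,(\sigma z-z).
\]
Then $T\in F_1.\Omega$ is fixed by $G^*$, and $vT=\gamma$.

Part (2) of Theorem~\ref{rational}, applied to $F_1.\Omega|\Omega$, shows that
\[
N=\Omega(T)^h=K^*(T)^h.\Omega .
\]
So $N|K^*(T)^h$ is a Galois extension, and its automorphisms are determined by their restrictions to $\Omega$. The group $G^*$ fixes $K^*(T)$ and preserves the valuation, so it fixes $K^*(T)^h$. Consequently $G^*$ is the full Galois group of $N|K^*(T)^h$. Since it fixes $F_0$, we obtain $F_0\subseteq K^*(T)^h$.
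\end{proof}

\begin{proof}[Proof of Theorem~\ref{embedding}]
The group $vK^*$ is divisible and nontrivial. So the cut of $\gamma$ in $vK^*$ is realized by the value of an element $T'$ of some elementary extension of $K^*$. The assignment $T\mapsto T'$ embeds the valued field $K^*(T)$ in this extension, and the embedding extends to $K^*(T)^h$. By Lemma~\ref{average} we have thus embedded $F_0$ over $B$. This completes the induction, and $F\subseteq L_n$ embeds in $K^*$ over $K$.

A variety with function field $F$ now has a $K^*$-rational point, and hence a $K$-rational point.
\end{proof}

\section{Tame points and the index}\label{sec_proofs}

We first combine the results of the last two sections. A passage to symmetric powers then allows us to treat Euler characteristics which are divisible by $p$.

\begin{proposition}\label{special}
Let $(K,v)$ be a perfect henselian semitame field of rank one, with divisible value group and algebraically closed residue field. Let $X$ be a nonempty proper $K$-scheme and $\cF$ a coherent sheaf on $X$. Then $X$ has a closed point whose degree divides $\chi(X,\cF)$.
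\end{proposition}

\begin{proof}
Assume first that $\chi(X,\cF)$ is prime to $p$. Take $Z\to X$ as in Lemma~\ref{minimal}. By Proposition~\ref{invariant} and Theorem~\ref{embedding}, $Z$ has a $K$-rational point. Hence so does $X$.

In general we may assume that $\chi(X,\cF)\neq0$. By Lemma~\ref{devissage} there is an integral projective $Z$ mapping to $X$ such that $\chi(Z,\cO_Z)=nu$, where $u$ is prime to $p$ and $n$ is a power of $p$ dividing $\chi(X,\cF)$. Take a very ample sheaf $\mathcal L$ on $Z$, and set $A_m:=H^0(Z,\mathcal L^m)$ and $h_m:=\dim A_m$. The symmetric power
\[
Y:=Z^n/S_n=\Proj\bigoplus_{m\geq0}\big(A_m^{\otimes n}\big)^{S_n}
\]
is projective. If $m$ is large and sufficiently divisible, then
\[
\chi(Y,\cO_Y(m))=\dim\big(A_m^{\otimes n}\big)^{S_n}=\binom{h_m+n-1}{n}.
\]
For large $m$, the number $h_m$ is given by a polynomial in $m$ with rational coefficients and constant term $nu$. So we can also arrange that $h_m\equiv nu \pmod{np}$. By Lucas' Theorem the binomial coefficient is then congruent to $u$ modulo $p$.

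By the first case, $Y$ has a $K$-rational point. It corresponds to a Galois stable unordered $n$-tuple of points of $Z(\tilde K)$. Hence $Z$, and therefore also $X$, has a closed point of degree at most $n$. This degree is a power of $p$, so it divides $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The perfect hull $K_1$ of $K^r$ satisfies the assumptions of Proposition~\ref{special}, and Euler characteristics do not change under field extensions. So $X$ has a point $x$ in a finite extension $L$ of $K_1$ whose degree divides $\chi(X,\cF)$. If $K$ is perfect, then $K_1=K^r$ and we are done.

Otherwise $X$ is smooth. Let $L_0$ be the separable closure of $K^r$ in $L$. Then $[L_0:K^r]=[L:K_1]$, and $L$ is the perfect hull of $L_0$. As $L_0$ is semitame, it is dense in $L$. Choose an open subscheme $U$ of $X$ with $x\in U(L)$ and an \'etale morphism $U\to\mathbb A^e_K$. By the implicit function theorem for henselian fields, the image of $U(L)$ in $L^e$ is open. So it contains a point of $L_0^e$. The fibre over this point is \'etale over $L_0$ and has an $L$-rational point. Since $L|L_0$ is purely inseparable, that point is $L_0$-rational.
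\end{proof}

\begin{proof}[Proof of Theorem~\ref{index}]
The pair $(X,\cF)$ is defined over a finite extension $K_0\subseteq K$ of $\Q_p^{ur}$ or of $k((t))$. The index over $K$ divides the index over $K_0$. By the theorem of \cite{ELW} recalled in the Introduction, the prime-to-$p$ part of the latter divides $\chi(X,\cF)$.

By Theorem~\ref{main} there are a finite tame extension $K_1|K$ and a finite extension $L|K_1$ of degree dividing $\chi(X,\cF)$ such that $X(L)\neq\emptyset$. The index of $X$ divides $[L:K_1][K_1:K]$. Since $Kv$ is algebraically closed, $[K_1:K]$ is prime to $p$. So the $p$-part of the index also divides $\chi(X,\cF)$.

The field $\Q_p^{ab}=\Q_p^{ur}(\zeta_{p^\infty})$ is semitame. A smooth projective rationally connected variety in characteristic $0$ satisfies $H^i(X,\cO_X)=0$ for $i>0$ (cf.~\cite[IV.3.8]{Ko}), so that $\chi(X,\cO_X)=1$. This proves the last assertion.
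\end{proof}

Theorem~\ref{main} also says something about fields which are not semitame. For the varieties in question, the wild ramification needed to obtain a point can be taken from any one fixed semitame tower.

\begin{corollary}\label{padic}
Let $K_0$ be a finite extension of $\Q_p$, and let $K_\infty=\bigcup_nK_n$ be a ramified $\Z_p$-extension of $K_0$, or the tower $K_n=K_0(\zeta_{p^n})$. Let $X$ be a proper $K_0$-variety with $\chi(X,\cO_X)$ prime to $p$. Then $X(K_n.K_0^r)\neq\emptyset$ for large $n$.

Moreover, every smooth projective rationally connected variety over the maximal tame extension of $\Q_p^{ab}$ has a rational point.
\end{corollary}

\begin{proof}
The field $K_\infty$ is deeply ramified \cite{CG} and its value group is $p$-divisible, so it is semitame. We have $K_\infty^r=K_\infty.K_0^r$. Now apply Theorem~\ref{main} to $K_\infty$, and for the second assertion to $(\Q_p^{ab})^r$.
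\end{proof}

Besides rationally connected varieties, the first assertion applies for instance to all Enriques surfaces, and to all K3 surfaces if $p$ is odd.

\begin{corollary}
Let $(K,v)$ be any henselian field of rank one and characteristic $p$, for example $\F_q((t))$. Every proper $K$-scheme which carries a coherent sheaf of Euler characteristic prime to $p$ has a point in a purely inseparable extension of a finite tame extension of $K$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} to the perfect hull of $K$.
\end{proof}

Finally, we show that absence of defect is no substitute for being semitame.

\begin{example}\label{ex}
Let $k$ be algebraically closed of characteristic $p$. Let $K$ be the henselization of the rational function field $k(a,b)$ with respect to the monomial valuation for which $va$ and $vb$ are rationally independent positive real numbers. Then $K$ has rank one and residue field $k$, and it is defectless by \cite{K1}. We have $vK^r=\Z_{(p)}va\oplus\Z_{(p)}vb$.

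A root $\vartheta$ of $Y^p-Y-a^{-1}$ generates a cyclic extension of $K^r$ of degree $p$, with value group $vK^r+\Z\frac{va}{p}$. The values of norms from this extension lie in $p\,vK^r+\Z va$. So $b$ is not a norm, and the cyclic algebra over $K$ given by $\vartheta$ and $b$ is not split by $K^r$. Its Severi--Brauer variety $X$ is smooth and projective with $\chi(X,\cO_X)=1$, but it has no point in a tame extension of $K$.
\end{example}

\end{document}
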